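# Einstein metrics collapsing to spherical space forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every spherical space form $X$ of dimension $n\ge3$ and every large $N$, we construct a positive Einstein metric on the manifold obtained from $X\times S^1$ by surgery on $N$ circles. This gives simply connected positive Einstein four-manifolds that are neither Hermitian nor toric. It also gives Einstein metrics on $\#_k(S^2\times S^m)$ for every $m\ge2$ and all large $k$, and static vacuum metrics on every spherical space form with sufficiently many punctures. The proof carries the Linearized Doubling method from minimal surfaces to the Einstein equation.

## 1. Introduction

### Previous results

Until 2026, the known closed simply connected positive Einstein four-manifolds were $S^4$ and the Hermitian examples on del Pezzo surfaces (see the list in [LS]). Ozuch [O], Li–Sun [LS], Broder–Lafuente [BL] and Chu–Stern [CS2] then constructed Einstein metrics on $\#_k(S^2\times S^2)$ for all $k$. Li and Sun also determined which simply connected four-manifolds carry toric Einstein metrics. All four constructions use a $T^2$-symmetry. To our knowledge, every known simply connected example is Hermitian or toric.

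Sha and Yang [SY] constructed metrics of positive Ricci curvature on $\#_k(S^2\times S^m)$; see also Anderson [An]. Einstein metrics on these manifolds are known for $m=2$ by the works above, and for $m=3$ from Sasakian geometry (see Kollár [Ko]). For $m\ge4$ we know of no construction with $k$ unbounded.

A compact orientable static three-manifold with positive cosmological constant, bounded by horizons, has finite fundamental group and spherical boundary components (Ambrozio [Am]). By Perelman's theorem it is a punctured spherical space form. Examples on punctured three-spheres with more than two horizons were recently found by Ozuch [O], LeFloch–Rozoy [LR] and McCormick [Mc].

### New results

Let $(X,g_0)=S^n/\Gamma$ be a closed manifold of curvature $1$, with $n\geq 3$. Let $X_N$ be $X$ minus $N$ disjoint open balls, and put
$$M_N(X)=\partial(X_N\times D^2).$$
The group $O(2)$ acts through $D^2$, fixing $N$ copies of $S^{n-1}$.

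**Theorem.** *For every $N\ge N_0(X)$, the manifold $M_N(X)$ carries a smooth $O(2)$-invariant metric $g_N$ with $\operatorname{Ric}(g_N)=(n-2)g_N$. These metrics have the following properties.*

1. *As $N\to\infty$ they converge to $(X,g_0)$ in the Gromov–Hausdorff sense, with volume comparable to $N^{-1/(n-2)}$.*
2. *The fixed spheres become equidistributed in $X$. At each of them the rescaled metrics converge to the Riemannian Schwarzschild metric.*
3. *Every Killing field of $g_N$, or of its universal cover, is a multiple of the generator of the circle action.*

We have $\pi_1M_N(X)=\Gamma$ and $M_N(S^n)=\#_{N-1}(S^2\times S^{n-1})$. This yields the following.

**Corollary.**

* (a) *For all large $k$, $\#_k(S^2\times S^2)$ carries a positive Einstein metric that is neither Hermitian nor toric.*
* (b) *Every finite fundamental group of a closed three-manifold, including the non-solvable binary icosahedral group, is the fundamental group of a closed positive Einstein four-manifold.*
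* (c) *For every $m\ge2$ and all large $k$, $\#_k(S^2\times S^m)$ carries a positive Einstein metric.*
* (d) *For $N\geq N_0(X)$, $X_N$ carries a static vacuum metric with positive cosmological constant and $N$ horizons of equal surface gravity.*

Thus in dimension three Ambrozio's restrictions are the only ones, up to finitely many values of $N$ for each $X$. The bound $N_0(X)$ is not explicit.

### Method

In Linearized Doubling, due to Kapouleas and developed by Kapouleas–McGrath [KM], two copies of a minimal surface are joined by many small catenoids. One solves a linear equation with a source at each neck, corrects the result modulo an obstruction space, and moves the necks until they balance.

We replace catenoids by Schwarzschild necks. The double of our static manifold consists of two copies of $X$ joined by $N$ such necks. We also use the observation of [KM] that the first harmonics on a neck obey a better estimate (Lemma 5).

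There are two new difficulties. First, $X\times S^1$ is not Einstein. The necks together supply the missing Ricci curvature, like the dust in Einstein's static universe or the black holes of Lindquist–Wheeler [LW]. They also add a zeroth-order term to the linearized operator, as in Cioranescu–Murat [CM].

Second, the necks fill $X$, so symmetry cannot balance them. We locate them by minimizing a Coulomb-type energy, an idea used for minimal doublings by Chu–Stern [CS1].

## 2. The Schwarzschild neck

The circle coordinate is $t$. Tensors are invariant under translation and reflection of $t$ unless stated otherwise. Put $\Lambda=n-2$ and $\Delta=\operatorname{div}\nabla$. Let $\Delta_L=\nabla^*\nabla+\cdots$ be the Lichnerowicz Laplacian and $\nabla^s$ the symmetrized derivative on one-forms. Set
$$\tau h=h-\tfrac12(\operatorname{tr}h)g,\qquad \beta h=-\operatorname{div}\tau h,\qquad\text{so that }\beta^*=\tau\nabla^s.$$
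We use the standard identities
$$D\mathrm{Ric}(h)=\tfrac12\Delta_Lh-\nabla^s\beta h,\qquad \beta(L_Vg)=\nabla^*\nabla V-\operatorname{Ric}(V),\tag{1}$$
$$(\Delta_L\nabla^2q)_{ij}=-\nabla_i\nabla_j\Delta q-(\nabla_iR_{jl}+\nabla_jR_{il}-\nabla_lR_{ij})\nabla^lq.\tag{2}$$

For the appropriate period of $t$, the metric
$$g_S=(1+r^{2-n})^{\frac4{n-2}}|dx|^2+\Big(\frac{1-r^{2-n}}{1+r^{2-n}}\Big)^2dt^2,\qquad r=|x|\ge1,$$
is smooth and Ricci-flat on $\mathbb R^2\times S^{n-1}$. We call a tensor *even* or *odd* according to its behaviour under pullback by $x\mapsto-x$.

There are smooth $O(n)$-equivariant families of functions with
$$\Delta y^a=0,\quad y^a=x^a+O(r^{3-n}),\qquad \Delta q^{ab}=\text{const},\quad q^{ab}=\tfrac12x^ax^b+O(r^{4-n}\log r).$$
To find them, separate variables. In degrees $1$ and $2$, the harmonic function regular at the horizon cannot decay, by the maximum principle. Its expansion then follows from the regular singular point at infinity. The radial part of $q^{ab}$ is found by direct integration.

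By (2), $\nabla^2y^a$ and $\nabla^2q^{ab}$ lie in the kernel of $\Delta_L$. The tensors $\nabla^2y^a$ are odd, trace-free, decaying, and not identically zero on the horizon. Put $Z_a=\chi_0\nabla^2y^a$, where $\chi_0\ge0$ is radial, equals $1$ near the horizon, and is supported in $r<2$.

**Lemma 1.**

(a) *The decaying invariant solutions of $\Delta_Lh=0$ are spanned by the $\nabla^2y^a$.*

(b) *For $2-n<\gamma<0$, the map $(v,c)\mapsto\Delta_Lv-\sum c_aZ_a$ is an isomorphism*
$$\{v\in C^{2,1/2}_\gamma: v\perp Z_a\ \forall a\}\times\mathbb R^n\to C^{0,1/2}_{\gamma-2},$$
*where the subscript is the growth rate. On odd tensors this holds for $2-n<\gamma<1$.*

*Proof.* On invariant tensors, $\Delta_L$ is asymptotic to the componentwise Laplacian of $\mathbb R^n$, so the weighted theory of [LM] applies. It has index zero for $2-n<\gamma<0$, and its cokernel is dual to its decaying kernel. On odd tensors there is no indicial root in $(1-n,1)$. Thus (b) follows from (a).

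A decaying solution $h$ is $O(r^{2-n})$. Both $\operatorname{tr}h$ and $\beta h$ are harmonic and decay, so they vanish. Hence $D\mathrm{Ric}(h)=0$. The kernel is finite-dimensional, so we may assume that $h$ is a single spherical harmonic mode, as in [KI]. We show that $h=L_Yg_S$ with $Y$ smooth and of polynomial growth, and we subtract such Lie derivatives freely. Write $g_S=V^2dt^2+V^{-2}dR^2+R^2g_{S^{n-1}}$.

*Tensor modes.* Here $h=R^2v(R)\mathbb T$, with $\mathbb T$ transverse-traceless on the sphere and $\nabla^*\nabla\mathbb T=\lambda\mathbb T$. The equation is $\Delta v=(\lambda+2)R^{-2}v$, so $v=0$.

*Vector modes.* A tangential vector field removes the mixed part. This leaves $R^2v(R)L_{\mathbb V}g_{S^{n-1}}$, with $\mathbb V$ divergence-free. By the Codazzi equation, $v$ is constant or $\mathbb V$ is Killing. In both cases $h$ is a Lie derivative.

*Scalar modes of degree $0$.* The linearized Birkhoff theorem gives $h=\alpha g_S+\alpha'V^2dt^2+L_{v\partial_R}g_S$ off the horizon. Boundedness forces $v=0$ at the horizon. The smoothness condition $V^{-2}h_{tt}=V^2h_{RR}$ there gives $\alpha'=0$. Decay gives $v=O(R)$, and then $\alpha=0$ from the $tt$ component.

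*Scalar modes of degree $l\ge1$.* Write a static metric as $e^{2u/(n-2)}\tilde g+e^{-2u}dt^2$. It is Ricci-flat exactly when
$$\Delta_{\tilde g}u=0,\qquad \operatorname{Ric}_{\tilde g}=\tfrac{n-1}{n-2}\,du^2.$$
For $g_S$ we have $\tilde g=ds^2+a^2g_{S^{n-1}}$, with $a^{n-2}=VR^{n-2}$, and $u'$ is a nonzero multiple of $a^{1-n}$. Put $H=a'/a$, so that $H'+(n-1)H^2=(n-2)a^{-2}$.

Let $\mathbb Y$ be a spherical harmonic with eigenvalue $\nu=l(l+n-2)$. Consider the variation $\dot u=D\mathbb Y$, $\dot{\tilde g}=2\mathbb Y(A\,ds^2+Ca^2g_{S^{n-1}})$. The mixed Ricci equation and the equation for $u$ read
$$C'-HA=-\tfrac{n-1}{(n-2)^2}u'D,\qquad D''+(n-1)HD'-\nu a^{-2}D+u'\big((n-1)C'-A'\big)=0.\tag{3}$$

If $l=1$, a radial field of size $O(R)$ makes $D=0$, and a tangential field removes the mixed part. Both fields are smooth, and the new variation is $O(\log R)$. By (3), $A$ is a multiple of $a^{n-1}$. Hence $A=0$ and $C$ is constant. This variation is generated by a conformal field of the sphere.

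If $l\ge2$, the Regge–Wheeler gauge removes the mixed and trace-free angular parts. It requires no integration and leaves $h$ smooth and bounded. The angular Ricci equations give
$$A=-(n-3)C,\qquad C''+(3n-5)HC'-\big(\nu-2(n-2)^2\big)a^{-2}C=0.$$
Thus $v=a^{2(n-2)}C$ solves $v''-(n-3)Hv'=\nu a^{-2}v$, whose growth rates at infinity are $l+n-2$ and $-l$. By (3), $(a^{n-3}C)'=O(a^{-2})$, so $v=O(a^{n-1})$. Therefore $v$ decays. It also vanishes at the horizon, so $v=0$ by the maximum principle. Then $A=C=D=0$.

We now have $h=L_Yg_S$, and $\nabla^*\nabla Y=0$ by (1). If $Y$ is unbounded, its leading term is a harmonic polynomial field. Since $h$ decays, this term is a Euclidean Killing field, hence a rotation. After subtracting that rotation and a combination of the $\nabla y^a$, the field $Y$ decays and so vanishes. ∎

## 3. Approximate metrics

Set
$$\delta=(|X|/N)^{1/n},\qquad \rho=\theta\delta,\qquad \bar g=g_0+dt^2,\qquad T=\Lambda\,dt^2-g_0.$$
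The small constant $\theta=\theta(X)$ is fixed in §7, and $N$ is always large. For every function $y$ on $X$,
$$\operatorname{Ric}(\bar g)-\Lambda\bar g=-T,\qquad \tau T=(n-1)\,dt^2,\qquad \beta(yT)=0.\tag{4}$$

Constants are independent of $N$ and of the positions of the necks. We write $A\lesssim B$ for $A\le CB$. We write $A\lessapprox B$ if $A\le C_a\delta^{-a}B$ for every $a>0$. The symbols $O$ and $\tilde O$ correspond to these two relations.

### A truncated neck

Let $\varphi\ge0$ be a smooth radial probability density on $\mathbb R^n$, supported in $\rho/2<r<\rho$ and rescaled from a fixed profile. Put
$$m=\frac{\delta^n}{2|S^{n-1}|},\qquad \hat z=m\,(r^{2-n}-r^{2-n}*\varphi).$$
Then $\hat z=0$ near and beyond $r=\rho$, and $2\Delta\hat z=\Lambda\delta^n\varphi$ for $r>0$. For $r\le\rho/2$ we have $\hat z=mr^{2-n}-m_0$, with a constant $m_0=O(\delta^2)$.

Define $\varepsilon$ by $\varepsilon^{n-2}=m/(1-m_0)$, so that $\varepsilon^{n-2}\asymp\delta^n$. On $r\ge\varepsilon$ put
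$$\hat g=(1+\hat z)^{\frac4{n-2}}|dx|^2+\Big(\frac{1-\hat z/(1-2m_0)}{1+\hat z}\Big)^2dt^2.$$
On $r\le\rho/2$ this is exactly a rescaled Schwarzschild metric with horizon $r=\varepsilon$. Give $t$ the period $\ell\asymp\varepsilon$ that makes it smooth. *All integrals in dimension $n+1$ are divided by $\ell$.*

Let $e=|dx|^2+dt^2$. On $\rho/2\le r\le\rho$ we have $\hat g=e-\frac4\Lambda\hat z\,(\Lambda dt^2-|dx|^2)+O(\delta^4)$. By (1), on that annulus,
$$\operatorname{Ric}(\hat g)=\delta^n\varphi\,(\Lambda dt^2-|dx|^2)+O(\delta^2).\tag{5}$$

### Gluing

Let $p=(p_1,\dots,p_N)$ have mutual distances greater than $6\rho$. Around $p_i$ use coordinates in which $g_0=(1+r^2/4)^{-2}|dx|^2$. Let $\varphi_{p_i}$ be $\varphi$ in these coordinates, normalized to have $g_0$-integral $1$. Put
$$\mu_i=\delta^n\varphi_{p_i},\qquad \mu=\sum_i\mu_i.$$
Then $0\le\mu\lesssim1$, and $\mu$ has mean $1$.

Let $\chi$ be a radial cutoff equal to $0$ for $r\le2\varepsilon$ and to $1$ for $r\ge3\varepsilon$, around each $p_i$. In $X\times S^1$, replace each set $\{r\le\rho\}$ by a copy $M_i$ of the truncated neck. The result is $M=M_N(X)$. Define
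$$g_p=\hat g+\chi\,(g_0-|dx|^2)\ \text{ on }M_i,\qquad g_p=\bar g\ \text{ elsewhere}.$$
Operators and inner products on $M$ refer to $g_p$. The map $\pi:M\to X$, given by $\chi x$ on $M_i$ and by projection elsewhere, is smooth.

On $M_i$ we reuse the names $y^a$ and $q^{ab}$ for $\varepsilon y^a(x/\varepsilon)$ and $\varepsilon^2q^{ab}(x/\varepsilon)$. Let $\mathcal Z$ be the span of the corresponding tensors $Z_{i,a}=\chi_0(r/\varepsilon)\nabla^2y^a$. They satisfy $|Z_{i,a}|\lesssim\varepsilon^{-1}$ and $\|Z_{i,a}\|_{L^2}^2\asymp\delta^n$.

### Norms

Extend $r$ by the constant $\rho$ outside the $M_i$. On $X$ use $\max(r,\varepsilon)$ in its place. Put
$$z=(\varepsilon/r)^{n-2},\qquad w=1+z/r,\qquad W=z/r^2\asymp(\delta/r)^n.$$
We shall constantly use
$$\delta^2\lesssim z\le1,\quad rw\lesssim1,\quad w^2\lesssim W,\quad z/r\lesssim\delta W,\quad \int_{M_i}w^2\lesssim\delta^n,\quad\int_{M_i}W\lessapprox\delta^n.\tag{6}$$

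For a weight $\varpi$, let $|A|_{k,\varpi}$ be the supremum of $\varpi^{-1}$ times the local scale-invariant $C^{k,1/2}$ norm of $A$ at scale $r$. The symbols $O(\varpi)$ and $\tilde O(\varpi)$ refer to these norms. They hold for all $k$ when the tensor is explicitly constructed, and for $k=0$ otherwise.

For tensors $h,f$ on $M$ and $u$ on $X\times S^1$, define
$$\|h\|=\sup|h|+|\nabla h|_{1,w},\qquad \|u\|_X=\sup|u|+|\nabla u|_{1,1},$$
$$\|f\|_*=\inf\{|F|_{1,w}+|f_0|_{0,W}: f=\operatorname{div}F+f_0\}.$$
By (6), a term $\tilde O(z/r)$ has $*$-norm $\tilde O(\delta)$, and a term $\tilde O(z)$ has $*$-norm $\tilde O(\delta^2)$. The product rule gives $\|f*h\|_*\lesssim\|f\|_*\|h\|$ for any contraction $f*h$.

### Transplanting tensors

On $\rho/2<r<\rho$, use a radial cutoff to interpolate from $q^{ab}$ to $\frac12x^ax^b$. Let $e_\alpha$ run through the constant tensors $e$ and $dx^adx^b$ $(a\le b)$. Let $H_\alpha$ run correspondingly through $\hat g$ and $\nabla^2_{\hat g}q^{ab}$.

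These tensors are even. They satisfy $H_\alpha=e_\alpha+\tilde O(z)$ for $r\ge2\varepsilon$, and $H_\alpha=e_\alpha$ near $r=\rho$. For $u=\sum u^\alpha e_\alpha$ put
$$Ju=\sum(u^\alpha\circ\pi)H_\alpha\ \text{ on }M_i,\qquad Ju=u\ \text{ elsewhere}.$$
Then $\|Ju\|\lessapprox\|u\|_X$. Also $Ju\perp\mathcal Z$, because $Ju$ is even on $r\le2\varepsilon$.

If $|F|_{1,1}+|f_0|_{0,1}\le1$, then
$$J(\operatorname{div}_{\bar g}F+f_0)=\operatorname{div}(\chi F)+\chi f_0+\tilde O(z/r).\tag{7}$$
For $r\ge3\varepsilon$ this follows from $g_p-\bar g=O(z)$. For $r\le3\varepsilon$ every term is $O(1/\varepsilon)$.

For $r\ge3\varepsilon$, the perturbations $\hat g-e=O(z)$ and $\bar g-e=O(r^2)$ produce cross terms $O(z)$ in the Ricci tensor. For $r\le3\varepsilon$ the Ricci tensor is bounded. Hence (4) and (5) give
$$E:=\operatorname{Ric}(g_p)-\Lambda g_p=J\big((\mu-1)T\big)+\tilde O(z),\qquad \operatorname{Ric}(g_p)=O(1).\tag{8}$$
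This error is not pointwise small, but it will be small in $\|\cdot\|_*$.

## 4. The linearized doubling solution

Define a bundle map $B$ by
$$B\bar g=0,\qquad BA=-2A-(\operatorname{tr}A)T\quad\text{for }A\in\operatorname{Sym}^2T^*X.$$
Let $\Pi$ be the $L^2$ projection onto $\{dy:\Delta y=-ny\}$. This space is zero unless $X=S^n$. Using $\bar g$, define the averaged operator
$$\bar Lu=(\Delta_L+B-2\Lambda)u-4\nabla^s\Pi\beta u.$$

Write $u=u^{\rm tf}+\psi g_0+yT$, with $u^{\rm tf}$ trace-free on $X$. The trace-free part of $\bar Lu$ is $(\nabla^*\nabla+2)u^{\rm tf}$. If $\psi$ and $y$ lie in the $\nu$-eigenspace of $-\Delta$, then
$$\bar L(\psi g_0+yT)=\big(a_\nu\psi+2(n-1)y\big)g_0+\big(-n\psi+(\nu+n^2-3n+4)y\big)T.$$
Here $a_\nu=\nu-2(n-1)$ for $\nu\ne n$, while the $\Pi$ term makes $a_n=n-2$. Eliminating $\psi$ gives the multiplier
$$\sigma(\nu)=\nu+n^2-3n+4+\frac{2n(n-1)}{a_\nu}.$$
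The spectrum of $X$ lies in $\{0,n\}\cup[2n+2,\infty)$. We have $\sigma(0)=(n-2)^2$, and $\sigma(\nu)>\nu$ on the positive spectrum. So $\bar L$ is injective. Having index zero, it is invertible.

Write $\sigma(-\Delta)=-\Delta+\mathcal R$. The operator $\mathcal R$ is bounded on $C^0$ and on $C^1$. The inverse $G=\sigma(-\Delta)^{-1}$ is pseudodifferential of order $-2$. Define
$$U=G(\mu-1),\qquad I(p)=\int_X(\mu-1)U\ \ge\int_X|\nabla U|^2,\qquad \Phi(p)=\delta+\|U\|_{C^1}.$$
The function $U$ has mean zero. Our linearized doubling solution is
$$u_p=-2\bar L^{-1}\big((\mu-1)T\big)=\psi g_0-2UT.$$

Interior Schauder estimates give $|\nabla U|_{1,1}+\|u_p\|_X\lesssim\Phi$. For any tensor $v$,
$$(\mu-1)v=-\operatorname{div}(dU\otimes v)+\nabla_{\nabla U}v+(\mathcal RU)v.$$
Therefore (7) implies
$$\|J((\mu-1)v)\|_*\lessapprox\Phi\|v\|_X,\qquad\|E\|_*\lessapprox\Phi.\tag{9}$$

We work in the open set $\mathcal O\subset X^N$ where the mutual distances exceed $6\rho$ and $\Phi<\delta^{1/(2n+3)}$. On $\mathcal O$, every quantity $\tilde O(\Phi)$ tends to zero uniformly.

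## 5. Solving modulo obstructions

Let $\xi_j^0$ be an orthonormal basis of the Killing one-forms of $X$, followed by one of the range of $\Pi$. Put $s_j=0$ in the first case and $s_j=\frac12$ in the second. Set $\xi_j=\chi\xi_j^0$ on $M$. With $\mathcal S(g)=\int((n-1)\Lambda-\operatorname{Scal}_g)\,dv_g$, define
$$\mathcal F(h,b)=\mathcal S(g_p+h)+\tfrac12\|\omega\|_{L^2}^2-\tfrac12\sum s_jb_j^2,\qquad \omega=\beta h-\eta,\quad\eta=\sum b_j\xi_j.$$

Stationarity in $b$ means
$$\langle\omega,\xi_j\rangle+s_jb_j=0.\tag{10}$$
The Gram matrix of the $\xi_j$ is the identity up to $\tilde O(\delta^2)$. So (10) determines $b$ linearly from $h$, with $|b|\lesssim\|\beta h\|_{L^1}\lesssim\|h\|$. We always impose (10).

Let $\mathcal E(g)$ be the $L^2(g_p)$-gradient of $\mathcal S$ at $g$. It vanishes exactly when $\operatorname{Ric}(g)=\Lambda g$. By (1),
$$\nabla_h\mathcal F=\mathcal E(g_p+h)+\beta^*\omega=\tau\big(E+\tfrac12Lh\big)+E*h+Q(h),\tag{11}$$
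where
$$Lh=(\Delta_L-2\Lambda)h-2\nabla^s\eta$$
and $Q$ is the nonlinear part of $\mathcal E(g_p+h)$.

After integration by parts, the Lagrangian of $\mathcal S(g_p+h)$ is quadratic in $\nabla h$ and otherwise depends only on $h$ and $\operatorname{Ric}(g_p)$. Hence
$$Q(h)=\operatorname{div}\big(A_1(h)\nabla h\big)+A_2(h)(\nabla h,\nabla h)+A_3(h),\tag{12}$$
with uniformly smooth coefficients, $A_1(0)=0$ and $A_3(h)=O(|h|^2)$. Since $w^2\lesssim W$, for small $h$ and $h'$,
$$\|Q(h)-Q(h')\|_*\lesssim(\|h\|+\|h'\|)\|h-h'\|.\tag{13}$$

**Lemma 2.** $\|LJu-J\bar Lu\|_*\lessapprox\Phi\|u\|_X$.

*Proof.* Let $\|u\|_X=1$, so that $\nabla^2u=O(1/r)$. We claim that on $M_i$,
$$\Delta_LJu=J(\Delta_L^{\bar g}u)+\sum u^\alpha\Delta_L^{\hat g}H_\alpha+\tilde O(z/r).\tag{14}$$

For $r\le3\varepsilon$, the $H_\alpha$ lie in the kernel of $\Delta_L^{\hat g}$, and every remaining term is $O(1/\varepsilon)$.

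For $r\ge3\varepsilon$, the operator $\Delta_L$ equals $\Delta_L^{\hat g}+\Delta_L^{\bar g}-\Delta_L^e$ up to an operator whose coefficients of order $j$ are $O(zr^j)$. The product rule gives
$$\Delta_L^{\hat g}Ju=\sum u^\alpha\Delta_L^{\hat g}H_\alpha+\Delta_L^eu+\tilde O(z/r).$$
Moreover $(\Delta_L^{\bar g}-\Delta_L^e)(Ju-u)=\tilde O(z)$, and $J$ changes $\Delta_L^{\bar g}u$ by $\tilde O(z/r)$. This proves (14).

The tensor $\Delta_L^{\hat g}H_\alpha$ is supported in $\rho/2\le r\le\rho$, and it vanishes when $H_\alpha=\hat g$. For $H_\alpha=\nabla^2q$, rewrite (2) as
$$(\Delta^{\hat g}_L\nabla^2q)_{ij}=(\operatorname{div}F)_{ij}+R_{il}\nabla^l\nabla_jq+R_{jl}\nabla^l\nabla_iq-R_{ij}\Delta q.$$
Here $F$ is linear in $\nabla\Delta q$ and $\operatorname{Ric}\otimes\nabla q$. So it is supported in the annulus and is $\tilde O(\delta)$. By (5), the other three terms equal $\mu_iBe_\alpha+\tilde O(\delta^2)$.

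Thus the middle term of (14), summed over $i$, is $J(\mu Bu)$ up to $*$-norm $\tilde O(\delta)$. By (9), we may replace $\mu$ by $1$ at a cost of $\tilde O(\Phi)$.

Finally, $\beta Ju-\chi\beta_{\bar g}u=\tilde O(z/r)$ has $L^1$ norm $\tilde O(\delta)$. So (10) gives
$$b_j=(1-s_j)^{-1}\langle\beta_{\bar g}u,\xi^0_j\rangle+\tilde O(\delta).$$
Also $\nabla^s\xi_j=J\nabla^s\xi^0_j+\tilde O(z/r)$, and $\nabla^s$ annihilates Killing forms. These facts produce the $\Pi$ term of $\bar L$. ∎

**Proposition 3.** *Let $p\in\mathcal O$. For each $f$ there is a unique $h\perp\mathcal Z$ with $Lh-f\in\mathcal Z$, and $\|h\|\lessapprox\|f\|_*$.*

*Proof.* Write $f=\operatorname{div}F+f_0$, with $|F|_{1,w}+|f_0|_{0,W}\le1$. Let $r_*=\varepsilon^{(n-2)/(n-1)}$ be the radius where $z/r=1$. Then $\varepsilon\ll r_*\ll\rho$.

Cut $F$ off between $r_*$ and $2r_*$, and cut $f_0$ off between $\rho/8$ and $\rho/4$. The inner pieces form a tensor $f^{\rm in}=O(W)$, because $w/r\lesssim W$ for $r\le2r_*$. The outer pieces of $F$ and $f_0$ are bounded in $|\cdot|_{1,1}$ and $|\cdot|_{0,1}$.

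On each neck apply Lemma 1(b), with $\gamma$ arbitrarily close to $2-n$. It gives $v\perp\mathcal Z$ solving the Schwarzschild equation $\Delta_Lv=f^{\rm in}$ modulo $\mathcal Z$, with $|v|_{2,z}\lessapprox1$. Cut each $v$ off between $\rho/4$ and $\rho/2$, and call the sum $h_1$. Then $\|h_1\|\lessapprox1$. There are three errors:

* The cutoff produces a term $\tilde O(1)$ supported in $r\ge\rho/4$.
* Replacing $\Delta_L^{\hat g}$ by $\Delta_L-2\Lambda$ produces $\tilde O(z)$.
* The $\eta$ term has $*$-norm $\tilde O(\delta)$, since $\|\beta h_1\|_{L^1}\lessapprox\delta$.

Hence, modulo $\mathcal Z$ and up to $*$-norm $\tilde O(\delta)$,
$$f-Lh_1=\operatorname{div}F'+f_0',\qquad |F'|_{1,1}+|f_0'|_{0,1}\lessapprox1,$$
where $F'$ and $f_0'$ vanish for $r\le r_*$.

Regard these as tensors on $X\times S^1$, and solve $\bar Lu=\operatorname{div}_{\bar g}F'+f'_0$. For every small $a>0$, the unweighted $C^{0,a}$ norm of $F'$ is $\tilde O(r_*^{-a})$. Schauder estimates in divergence form therefore give $\|u\|_{C^1}\lessapprox1$. Interior estimates at scale $r$, applied after subtracting a constant from the components of $u$, give $\|u\|_X\lessapprox1$.

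By Lemma 2 and (7), $h_1+Ju$ solves the equation modulo $\mathcal Z$ with an error of $*$-norm $\tilde O(\Phi)=o(1)$. Iteration gives existence and the bound. Uniqueness follows because $L$, as a map from $\mathcal Z^\perp$ to the quotient by $\mathcal Z$, has index zero. ∎

**Proposition 4.** *For $p\in\mathcal O$ there is a smooth $h\perp\mathcal Z$, depending smoothly on $p$, such that $g=g_p+h$ satisfies*
$$\mathcal E(g)+\beta^*\omega=\sum c_{i,a}Z_{i,a},\qquad\|h\|\lessapprox\Phi,\qquad\|h-Ju_p\|\lessapprox\Phi^2.\tag{15}$$

*Proof.* By (9), (11), (13) and Proposition 3, the equation is a contraction on the ball $\|h\|\le\delta^{1/(4n+6)}$. Its solution satisfies $\|h\|\lessapprox\Phi$.

By (8), (11) and Lemma 2, $L(h-Ju_p)$ has $*$-norm $\tilde O(\Phi^2)$ modulo $\mathcal Z$. This gives the last estimate. Elliptic regularity gives smoothness. The implicit function theorem gives smooth dependence on $p$, once nearby manifolds are identified by diffeomorphisms. ∎

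By uniqueness and $O(n)$-equivariance, the value of $\mathcal F$ at this solution does not depend on the frames chosen at the $p_i$. It defines a smooth function on $\mathcal O$,
$$\hat I(p)=-\frac{\mathcal F}{(n-1)\Lambda}.$$

## 6. The force on a neck

Let $h^-$ be the odd part of $h$ on $M_i$, and write $c_i=(c_{i,a})_a$.

**Lemma 5.** $|h^-|_{2,r}+|c_i|\lessapprox\Phi$.

*Proof.* On the connected annulus $\rho/8\le r\le\rho$, the Cartesian components of $h$ have gradient $\tilde O(\Phi)$ in $|\cdot|_{1,1}$. This gives the estimate for $h^-$ there.

The reflection $x\mapsto-x$ is an isometry of $(M_i,g_p)$. Subtract from (15) its pullback under this reflection. Since $\beta^*\eta=\tilde O(\Phi w)$, on $r\le\rho/2$ we obtain
$$\Delta_L^{\hat g}h^--2\sum_ac_{i,a}Z_{i,a}=\mathcal Ph^-+\tilde O(\Phi/r).$$
Here $\mathcal P$ is a linear second-order operator. By (12), its coefficients of order $j$ are $\tilde O(\Phi r^{j-2})$.

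Cut $h^-$ off between $\rho/4$ and $\rho/2$, and apply the odd case of Lemma 1(b) with $\gamma=1-a$. After rescaling,
$$|h^-|_{2,r^{1-a}}+\varepsilon^a|c_i|\le\tilde O(\Phi)\,|h^-|_{2,r^{1-a}}+\tilde O(\Phi).$$
Absorb the first term on the right. Since $a>0$ is arbitrary, the lemma follows. ∎

Let $K_a=\partial_a+O(r^2)$ be the odd local Killing fields of $g_0$ at $p_i$. Write $\partial_{i,a}$ for differentiation of $p_i$ along $K_a$.

On $M_i$ let $Y_a$ equal $\nabla_{\hat g}y^a$ for $r\le\rho/2$, interpolated radially to $K_a$ near $r=\rho$. Then $Y_a=K_a+O(z)$ for $r\ge2\varepsilon$. Put
$$k_{i,a}=-L_{Y_a}g_p\ \text{ on }M_i,\qquad k_{i,a}=0\ \text{ elsewhere}.$$
This tensor is smooth and odd. It satisfies
$$k_{i,a}=O(z/r),\qquad|\beta k_{i,a}|\lesssim1,\qquad-\langle Z_{i,a},k_{i,a}\rangle\asymp\delta^n,\qquad\langle Z_{i,b},k_{i,a}\rangle=0\ \ (b\ne a).\tag{16}$$
The second bound uses (1), the harmonicity of $\nabla y^a$ on Schwarzschild, and $g_p-\hat g=O(r^2)$.

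**Proposition 6.** *For $p\in\mathcal O$,*
$$\big|\partial_{i,a}\mathcal F-\langle\mathcal E(g),k_{i,a}\rangle\big|\lessapprox\Phi\Big(\int_{M_i}W|\omega|+\delta^n|c_i|\Big),\tag{17}$$
$$|\partial_{i,a}\hat I-\partial_{i,a}I|\lessapprox\Phi^2\delta^n.\tag{18}$$

*Proof.* Drop the indices from $K,Y,k$. Extend $Y$ outside $M_i$ as $K$, cut off between $2\rho$ and $3\rho$. Identify the manifolds for nearby positions of $p_i$ by this flow outside $M_i$, and by the identity in neck coordinates on $M_i$. Then
$$\dot g_p=L_Yg_p+k,\qquad\dot\xi_j=L_Y\xi_j+\xi_j',$$
where $\xi'_j=O(z/r)$ is supported in $M_i$.

The constraint $h\perp\mathcal Z$ does not change, so $\dot h$ contributes nothing to the derivative of $\mathcal F$. By (10), neither does $\dot b$. Also, $\mathcal F$ is invariant under simultaneous pullback of $g_p$, $h$ and the $\xi_j$. Subtracting this invariance identity for $Y$ gives
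$$\partial_{i,a}\mathcal F=\langle\mathcal E(g),k\rangle+\Theta(h,\eta)-\sum_jb_j\langle\omega,\xi'_j\rangle-\sum_bc_{i,b}\langle Z_{i,b},L_Yh\rangle.\tag{19}$$
Here $\Theta$ is the derivative of $\frac12\|\beta h-\eta\|^2_{L^2}$ when the background metric varies by $k$, with $h$ and $\eta$ fixed. Thus
$$|\Theta|\lesssim\int|\omega|\big(|k||\nabla h|+|\nabla k||h|+|k||\omega|\big).$$
Now (17) follows from (6), (15), (16) and $|\omega|\lessapprox\Phi w$.

For (18) we use parity. Since $k$ is odd, the quadratic form $\Theta$ vanishes on even pairs $(h,\eta)$. So each of its terms contains an odd factor. By Lemma 5,
$$|h^-|\lessapprox\Phi r,\qquad|\nabla h^-|+|\eta^-|+|\omega^-|\lessapprox\Phi.$$
Hence $|\Theta|\lessapprox\Phi^2\int_{M_i}(W+wz/r)\lessapprox\Phi^2\delta^n$. The last two terms of (19) obey the same bound, by (6) and Lemma 5.

It remains to compute
$$\langle\mathcal E(g),k\rangle=\langle\mathcal E(g_p),k\rangle+D^2\mathcal S_{g_p}(k,h)+\langle Q(h),k\rangle.$$
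The first term vanishes by parity. The third equals $\langle Q(h)-Q(h-h^-),k\rangle$. After integrating the divergence in (12) by parts, Lemma 5 bounds it by $\tilde O(\Phi^2)\int_{M_i}W$.

For the second term, regard $\mathcal E$ as a contravariant tensor density. By naturality, its derivative in the direction $k=-L_Yg_p$ is $-L_Y\mathcal E(g_p)$ on $M_i$. By (4) and (8), this equals $-(n-1)K(\mu_i)\,\partial_t^2+\tilde O(z/r)$. Therefore
$$D^2\mathcal S_{g_p}(k,h)=(n-1)\int_X\mu_i\,K(h_{tt})+\tilde O(\Phi\delta^{n+1}).$$
On the support of $\mu_i$, (15) gives $K(h_{tt})=-2\Lambda K(U)+\tilde O(\Phi^2)$. Since $\partial_{i,a}I=2\int\mu_iK(U)$, we obtain (18). ∎

## 7. A balanced configuration

**Proposition 7.** *If $\theta$ is small and $N$ is large, then $\hat I$ has a critical point in $\mathcal O$ with $\Phi\lesssim\delta$.*

*Proof.* Let $\mathcal C$ be the compact set of configurations with mutual distances at least $20\rho$ and $I\le\delta$.

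*Step 1: $\mathcal C$ is a nonempty subset of $\mathcal O$.* Since $\mu$ is bounded, $U$ is bounded in $C^{1,1/2}$. So $|\nabla U|\ge\frac12\sup|\nabla U|$ on a ball of radius comparable to $\sup|\nabla U|^2$. This gives
$$\sup|\nabla U|\lesssim I^{1/(2n+2)},$$
and hence $\mathcal C\subset\mathcal O$.

By Gigante–Leopardi [GL, Theorem 2], for large $N$ there is a partition of $X$ into $N$ sets of equal volume, each containing a ball of radius $c\delta$ and contained in one of radius $C\delta$. Take $\theta<c/10$, and let the $p_i$ be the centres of the inner balls. Comparing $\mu_i$ with the indicator function of its cell gives $I\lesssim\delta\sup|\nabla U|$. Hence $I=o(\delta)$, and this configuration lies in $\mathcal C$.

Let $p$ minimize $\hat I$ on $\mathcal C$. We show that $p$ is an interior point.

*Step 2: the potential of one neck.* Fix $i$. Let $2\delta^nP(x)$ be the value of $I$ when $p_i$ is replaced by an arbitrary point $x\in X$. With $\mathsf Sv(x)=\int\varphi_xv$,
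$$P=\text{const}+\mathsf S(U-G\mu_i)+\tfrac12\delta^n\langle\varphi_x,G\varphi_x\rangle.$$
The radial averaging operator $\mathsf S$ commutes with $\Delta$. The kernel bounds for $G$ give $|G\mu_i|\lesssim\delta^2$ and $|\nabla G\mu_i|\lesssim\delta$.

The kernel of $G$ is a sum over $\Gamma$ of a rotation-invariant kernel on $S^n$ that is smooth off the diagonal. So the last term of $P$ is constant up to $O(\delta^n)$ in $C^2$.

Put $\tilde P=P+\operatorname{dist}(\cdot,p_i)^2$. For large $N$, Laplacian comparison gives, in distributions,
$$\Delta\tilde P\le2n+2-\sum_{j\ne i}\mathsf S\mu_j.$$
We now use the superharmonicity argument for separation of Coulomb minimizers, which goes back to Lieb. Suppose $\operatorname{dist}(x,p_j)\le20\rho$ for some $j\ne i$. Then $\mathsf S\mu_j$ has mass $\delta^n$ within distance $22\rho$ of $x$. By Green's formula, the mean of $\tilde P$ on the sphere of radius $\delta$ about $x$ is at most
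$$\tilde P(x)+C_n\delta^2-c_n\big((22\theta)^{2-n}-1\big)\delta^2.$$
The positive constants here depend only on $n$. Fix $\theta$ so small that
$$\tilde P(x)\ge\min\tilde P+\delta^2\quad\text{whenever }\operatorname{dist}(x,p_j)\le20\rho\text{ for some }j\ne i.\tag{20}$$

*Step 3: moving one neck.* Let $x^*$ minimize $\tilde P$, and put $D=\operatorname{dist}(x^*,p_i)$. By (20) and $P(x^*)\le P(p_i)$, replacing $p_i$ by $x^*$ gives another point of $\mathcal C$.

Join $p_i$ to $x^*$ by a path of length at most $2D$ that avoids the disjoint open balls of radius $8\rho$ about the other points. Along this path $\Phi$ changes by $O(\delta)$, so the configurations stay in $\mathcal O$. Minimality and (18) give
$$0\le P(x^*)-P(p_i)+o(\Phi)D,$$
where $\Phi=\Phi(p)$. Hence, uniformly in $i$,
$$\tilde P(p_i)-\min\tilde P\le o(\Phi)D-D^2\le o(\Phi^2).\tag{21}$$

*Step 4: $\Phi\lesssim\delta$.* Suppose $\Phi/\delta\to\infty$ along a sequence. For any choice of indices $i$, consider
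$$v_N(y)=\Phi^{-2}\big(U(\exp_{p_i}(\Phi y))-U(p_i)\big).$$
These functions have bounded gradient and bounded Laplacian in the rescaled metrics. So they subconverge in $C^1_{\rm loc}(\mathbb R^n)$ to a function $v$.

The difference $P-U$ is constant up to $O(\delta\Phi)=o(\Phi^2)$. Thus (21) gives $v(y)+|y|^2\ge0=v(0)$, and so $\nabla v(0)=0$. Since the indices were arbitrary, $|\nabla U|=o(\Phi)$ uniformly on the balls of radius $\rho$ about the $p_i$.

Outside these balls, $\Delta U=1+\mathcal RU\ge\frac12$. Bochner's formula gives $\Delta|\nabla U|^2\ge-C\Phi^2$ there. So $|\nabla U|^2+2C\Phi^2U$ is subharmonic outside the balls, and
$$\sup_X|\nabla U|^2\le o(\Phi^2)+O(\Phi^3).$$
This contradicts $\Phi\lesssim\delta+\sup|\nabla U|$.

*Step 5: conclusion.* The right side of (21) is now $o(\delta^2)$. By (20), all mutual distances exceed $20\rho$. Also $I\lesssim\Phi^2\lesssim\delta^2$, so $I<\delta$. Thus $p$ is interior to $\mathcal C$, and it is a critical point. ∎

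## 8. The obstructions vanish

Hardy's inequality holds on Schwarzschild because $n\ge3$. Combined with the Poincaré inequality on the outer annulus, it gives
$$\int_{M_i}r^{-2}(y-\bar y)^2\lesssim\int_{M_i}|\nabla y|^2,$$
where $\bar y$ is the mean of $y$ on $\rho/2\le r\le\rho$. Apply this to $y=|V|$, and use (6) and $W\le r^{-2}$. We get
$$\int w^2|V|^2\lesssim\|V\|_{H^1}^2,\qquad\int W|V|^2\lessapprox\|V\|_{H^1}^2.\tag{22}$$

**Lemma 8.** *Let $\omega_N$ be invariant one-forms bounded in $H^1(M_N)$. A subsequence of $\chi\omega_N$ converges in $L^2(X)$ to some $\omega_\infty\in H^1(X)$. Moreover $\|\omega_N\|_{L^2}\to\|\omega_\infty\|_{L^2}$, and $1_{\{r\ge3\varepsilon\}}\nabla\omega_N\rightharpoonup\nabla\omega_\infty$ weakly in $L^2$.*

*Proof.* On $r\ge2\varepsilon$, both $\nabla\chi$ and the difference between the connections of $g_p$ and $\bar g$ are $O(z/r)$. By (22), $\chi\omega_N$ is bounded in $H^1(X)$, so Rellich's theorem applies. By (6) and (22), the errors $\int z|\omega_N|^2$ and $\int(z/r)|\omega_N|$ tend to zero. So does the volume of $\{r\le3\varepsilon\}$. This identifies the limits. ∎

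**Proposition 9.** *For large $N$, the metric $g$ at the critical point of Proposition 7 is Einstein.*

*Proof.* Write $\mathcal E=\mathcal E(g)$ and
$$A^2=\|\omega\|_{H^1}^2+\delta^n\sum_i|c_i|^2.$$
By (15), $\|\mathcal E\|_{L^2}\lesssim A$. We must show that $A=0$.

Criticality, (17), (22) and the Cauchy–Schwarz inequality give
$$\delta^{-n}\sum_{i,a}\langle\mathcal E,k_{i,a}\rangle^2\le o(1)A^2,\qquad\sum_{i,a}|\langle\mathcal E,k_{i,a}\rangle|\le o(1)A.\tag{23}$$
Diffeomorphism invariance gives $\langle\mathcal E,L_Vg\rangle=0$ for every $V$. By (22), $\|L_Vh\|_{L^2}\lesssim\|h\|\,\|V\|_{H^1}$. Therefore
$$|\langle\mathcal E,L_Vg_p\rangle|\le o(1)A\,\|V\|_{H^1}.\tag{24}$$

Insert $\mathcal E=-\beta^*\omega+\sum c_{i,a}Z_{i,a}$ into (23) and use (16). This gives
$$\delta^n\sum|c_i|^2\lesssim\|\omega\|_{L^2}^2+o(1)A^2.$$
Next take $V=\omega$ in (24) and use (1). This gives
$$\|\nabla\omega\|_{L^2}^2\lesssim\|\omega\|_{L^2}^2+\Big(\delta^n\sum|c_i|^2\Big)^{1/2}\|\nabla\omega\|_{L^2}+o(1)A^2.$$
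Together these imply $A\lesssim\|\omega\|_{L^2}$.

Suppose $\omega\ne0$ for infinitely many $N$. Divide $\omega$, $c$ and $\mathcal E$ by $\|\omega\|_{L^2}$, so that $A$ is bounded. Lemma 8 gives a limit $\omega_\infty$ of norm $1$. By (10), it is orthogonal to all Killing forms of $X$.

Let $V^0$ be a smooth vector field on $X$. Near $p_i$ write $V^0=\sum V^aK_a$. Define $V=\sum(V^a\circ\pi)Y_a$ on $M_i$, and $V=V^0$ elsewhere. Since $|\nabla V|\lesssim w$, the field $V$ is bounded in $H^1$. Put
$$k_V=L_Vg_p+\sum_{i,a}V^a(p_i)\,k_{i,a}.$$
By (23) and (24), $\langle\mathcal E,k_V\rangle\to0$. On $M_i$,
$$k_V=\sum_a\big(V^a(p_i)-V^a\circ\pi\big)k_{i,a}+2\sum_a d(V^a\circ\pi)\odot Y_a^\flat.$$
So $k_V$ is bounded, and it equals $L_{V^0}\bar g+O(z)$ for $r\ge3\varepsilon$.

The tensor $\sum c_{i,a}Z_{i,a}$ is bounded in $L^2$, and the volume of its support tends to zero. Its pairing with $k_V$ therefore tends to zero. Hence $\langle\beta^*\omega,k_V\rangle\to0$. Since $\|z\|_{L^2}\to0$, Lemma 8 and (1) give
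$$\langle\omega_\infty,(\nabla^*\nabla-(n-1))V^0\rangle=0\quad\text{for all }V^0.$$

Thus $\nabla^*\nabla\omega_\infty=(n-1)\omega_\infty$. Taking the divergence gives $-\Delta\operatorname{div}\omega_\infty=2(n-1)\operatorname{div}\omega_\infty$. Since $n<2(n-1)<2n+2$, this number is not an eigenvalue, so $\operatorname{div}\omega_\infty=0$. Consequently
$$2\int|\nabla^s\omega_\infty|^2=\int\big(|\nabla\omega_\infty|^2-(n-1)|\omega_\infty|^2\big)=0.$$
So $\omega_\infty$ is a nonzero Killing form orthogonal to all Killing forms, a contradiction. Therefore $\omega=0$ for large $N$. Then $A=0$ and $\mathcal E=0$. ∎

## 9. Proofs of the Theorem and Corollary

Proposition 9 gives the Einstein metrics $g_N=g_p+h$, with $\|h\|\lessapprox\delta$.

*Property 1.* On $r\ge r_*$ we have $g_N=(1+o(1))\bar g$, and the circles have length $O(\varepsilon)$. The regions $r\le r_*$ have diameter $O(r_*)=o(\delta)$ and mutual distances $\gtrsim\delta$. Any path can be rerouted around them, changing its length by at most a factor $1+o(1)$ and an additive $o(1)$. So $\pi$ is an $o(1)$-isometry. The unnormalized volume is $(1+o(1))\,\ell\,|X|\asymp N^{-1/(n-2)}$.

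*Property 2.* Since $U\to0$, we have $\mu\to1$ weakly. This is equidistribution. Convergence to Schwarzschild at scale $\varepsilon$ follows from $\|h\|\to0$.

*Property 3.* The argument uses only estimates that lift to the universal cover. By (22), the $H^1$ norms for $g_N$ and $g_p$ agree up to a factor $1+o(1)$, and Lemma 8 also holds for the connection of $g_N$. Every Killing field $\xi$ of $g_N$ satisfies
$$\int|\nabla\xi|^2=(n-2)\int|\xi|^2.\tag{25}$$

Split the complexified Killing algebra into weight spaces for the circle. If $\xi$ has nonzero weight, then $|\xi|$ is invariant and
$$\varepsilon^{-1}|\xi|\lesssim|L_{\partial_t}\xi|\lesssim|\nabla\xi|+w|\xi|.$$
For large $N$, (22) and (25) force $\xi=0$.

A circle-invariant Killing field splits under $t\mapsto-t$ into a Killing field $y\,\partial_t$ and an $O(2)$-invariant Killing field. In the first, $y$ must be constant. Suppose the second is nonzero for infinitely many $N$. After normalization, Lemma 8 gives a Killing field $\xi_\infty$ on $X$ of norm $1$, and (25) gives $\int|\nabla\xi_\infty|^2\le n-2$. But on $X$ this integral equals $n-1$. This contradiction completes the proof of the Theorem. ∎

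*Proof of the Corollary.* The surgeries kill exactly the circle factor of $\pi_1(X\times S^1)$, so $\pi_1M_N(X)=\Gamma$. For $X=S^n$, the manifold $X_N\times D^2$ is a boundary connected sum of $N-1$ copies of $S^{n-1}\times D^3$. This identifies $M_N(S^n)$ and proves (c). Together with Perelman's elliptization theorem, the computation of $\pi_1$ proves (b).

For (a), Property 3 excludes a torus action. Closed positive Hermitian Einstein four-manifolds are del Pezzo surfaces [L], and so have $b_2\le9$.

For (d), $O(2)$-invariance means that $g_N=g'+V^2dt^2$, where $g'$ is a metric on $X_N$ and $V$ vanishes exactly on $\partial X_N$. The Einstein equation becomes the static system
$$\nabla^2V=V(\operatorname{Ric}_{g'}-\Lambda g'),\qquad\Delta V=-\Lambda V.$$
Smoothness of $g_N$ gives $|\nabla V|=2\pi/\ell$ on every boundary component. ∎
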